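\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[The Innovation Problem with Feedback]{The Innovation Problem for Information Processes with Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An information process is a Brownian motion with a drift that depends on a hidden variable, such as a default time, and on the current position. The innovation problem of Frost and Kailath asks whether this process can be recovered from its innovation. We solve the problem for bounded drifts in terms of their modulus of continuity $\omega$ in the position: recovery is always possible if and only if $\int_0^1x^{-1/3}\omega(x)^{-2/3}\,dx=+\infty$. The critical modulus is thus $x\log^{3/2}(1/x)$. In particular, the innovations conjecture is false for time-homogeneous Markov models whose coefficients are H\"older continuous of every order less than one. It fails when the hidden variable is a single coin toss, and it fails for a diffusion with identity diffusion matrix whose filter is that of Kalman and Bucy. In these examples the conditional law of the observation given the whole innovation path has no atoms.
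\end{abstract}

\maketitle

\section{Introduction}
\noindent In information-based models of credit risk, the market learns about a default time $\tau$ by watching a noisy process whose drift depends on $\tau$. In the model of Bedini, Buckdahn and Engelbert \cite{BBE}, studied further in \cite{BBE2,BH,EL}, this \textit{information process} $\beta$ is a Brownian bridge on $[0,\tau]$. Before default it solves an equation of the form
\begin{equation}\label{eq:info}
\beta_t=\int_0^th(s,\tau,\beta_s)\,ds+B_t,
\end{equation}
where $B$ is a Brownian motion independent of $\tau$ and $h(s,r,x)=-x/(r-s)$. The dependence of $h$ on the position $x$ is called \textit{feedback}. The market does not see $B$. It describes the motion of $\beta$ and of prices by means of the \textit{innovation}
\begin{equation}\label{eq:innov}
b_t:=\beta_t-\int_0^t\E\big[h(s,\tau,\beta_s)\,|\,\mathcal F^\beta_s\big]\,ds,
\end{equation}
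which is a Brownian motion in the filtration $\F^\beta$ generated by $\beta$. The \textit{innovation problem} asks whether $\F^b=\F^\beta$. In financial terms, it asks whether prices are functions of the Brownian motion that drives them.

We answer this question for bounded $h$, in terms of the modulus of continuity $\omega$ of $h$ in the variable $x$. If
\begin{equation}\label{eq:test}
\int_0^1\frac{dx}{x^{1/3}\,\omega(x)^{2/3}}=+\infty,
\end{equation}
then $\F^b=\F^\beta$ in every dimension and for every law of $\tau$. If the integral is finite, there is a periodic function $g$ with modulus $O(\omega)$ such that the equality fails for
\begin{equation}\label{eq:coin}
d\beta_t=\theta\,\big(1+g(\beta_t)\big)\,dt+dB_t,\qquad\beta_0=0,
\end{equation}
where $\theta=\pm1$ is an unknown sign. Given the whole path of $b$, the law of $\beta$ on any interval $[0,t]$ then has no atoms. For $\omega(x)=x\log^{\gamma}(1/x)$, condition \eqref{eq:test} means $\gamma\le3/2$. The bridge has an unbounded drift and serves here only as motivation.

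Earlier work on the problem is of two kinds. The conjecture that $\F^b=\F^\beta$ goes back to Frost \cite{Fr} and Kailath \cite{Ka}, and the first line of work proves it in special cases. Without feedback, it was established by Clark \cite{Cl} for bounded signals and by Allinger and Mitter \cite{AM} for signals of finite expected energy. Krylov \cite{Kr} proved it for partially observed diffusions with sufficiently smooth coefficients, and Heunis and Lucic \cite{HL} for a class of signals influenced by the observation. We refer to \cite{He} for a survey and to \cite{Us} for a reformulation in terms of entropy. On the other side, Bene\v s \cite{Be} showed that Tsirelson's equation \cite{Ts} refutes the conjecture when the drift may be an arbitrary functional of the past. Tsirelson's drift reads the past path on infinitely many time scales, and his equation has no strong solution to begin with. Equation \eqref{eq:info}, by contrast, always has a unique strong solution, by the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. In \eqref{eq:coin} the information is therefore lost in the act of filtering. We know of no earlier counterexample in a time-homogeneous Markov model with continuous coefficients, and of no earlier sharp condition on the feedback.

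The exponents in \eqref{eq:test} have a simple origin. Suppose that two observation paths with the same innovation are at distance $x$. In time $t$ their a posteriori distributions separate by about $\omega(x)t^{1/2}$, so the paths separate by about $\omega(x)t^{3/2}$. The distance thus doubles in time $(x/\omega(x))^{2/3}$, and \eqref{eq:test} says that these times have an infinite sum over dyadic $x$. Two difficulties have to be overcome. The direct effect of the drift is of order $\omega(x)t$, which is larger, and it must be shown to cancel. For this we use Zvonkin's method. In the counterexample we must also prove that the two paths do not merge again. For this we compare their difference with an integrated Brownian motion, by a change of variables which Gomez et al.\ \cite{GLMNS} used for the equation $\ddot x=|x|^\alpha\dot B$, together with a perturbed test function in the sense of \cite{PSV}. The idea of proving non-uniqueness by showing that nearby solutions separate quickly appears in Barlow \cite{Ba}.

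The plan is the following. Section 2 fixes notation and recalls the coupling of Yamada and Watanabe. Section 3 defines the model and gives the equations for the Bayes estimates. Section 4 proves that \eqref{eq:test} is sufficient. Section 5 constructs the function $g$, and Section 6 proves the separation of solutions. Section 7 contains the main theorem and a counterexample with a nondegenerate diffusion. Section 8 applies the result to a defaultable bond. Two analytic lemmas are proved in the Appendix.

\section{Preliminaries}
\noindent All filtrations satisfy the usual conditions, and $\F^X=(\mathcal F^X_t)_{t\ge0}$ is the smallest such filtration to which the process $X$ is adapted. A measure without atoms is called \textit{diffuse}. The letters $c$ and $C$ denote positive constants that may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$.

\begin{defn}
A \textit{modulus} is a continuous, concave, nondecreasing function $\omega$ on $\R_+$ which vanishes at $0$ and only there. We put
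\[
\Lambda(x):=\frac{\omega(x)}{x},\qquad \mathcal I(\omega):=\int_0^1\Lambda(x)^{-2/3}\,\frac{dx}{x}.
\]
\end{defn}
Thus $\mathcal I(\omega)$ is the integral in \eqref{eq:test}. The function $\Lambda$ is nonincreasing. Hence
\begin{equation}\label{eq:lin}
\omega(x)\le\Lambda(\ep)(\ep+x),\qquad x\ge0,\ \ep>0,
\end{equation}
and, for every $M>1$,
\begin{equation}\label{eq:series}
\mathcal I(\omega)=+\infty\quad\Longleftrightarrow\quad\sum_{n\ge0}\Lambda(M^{-n})^{-2/3}=+\infty.
\end{equation}

The following construction is due to Yamada and Watanabe.

\begin{lem}\label{lem:YW}
Let $Z$ and $\tilde Z$ be continuous adapted processes with values in a Polish space, defined on two filtered probability spaces which carry $d$-dimensional Brownian motions $b$ and $\tilde b$. There is a filtered probability space with a Brownian motion and two adapted processes, again denoted by $b$, $Z$, $\tilde Z$, such that:
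\begin{enumerate}
\item[(i)] $(Z,b)$ and $(\tilde Z,b)$ have the laws of the two given pairs;
\item[(ii)] $Z$ and $\tilde Z$ are conditionally independent given $b$.
\end{enumerate}
Moreover, the conditional law of $(Z_s)_{s\le t}$ given $b$ is $\mathcal F^b_t$-measurable.
\end{lem}
\begin{proof}
See the proof of \cite[Ch.~IV, Theorem 1.1]{IW}.
\end{proof}

We say that $Z$ and $\tilde Z$ are \textit{glued along $b$}. Stochastic differential equations satisfied by the given pairs remain valid after gluing.

\begin{rem}\label{rem:YW}
Suppose that the two pairs have the same law. Then the conditional probability, given $b$, that $Z=\tilde Z$ on $[0,t]$ is the sum of the squared masses of the atoms of the conditional law of $(Z_s)_{s\le t}$. So if $Z=\tilde Z$ a.s., then $Z$ is $\F^b$-adapted. If $\PP(Z=\tilde Z\text{ on }[0,t])=0$, then that conditional law is a.s.\ diffuse.
\end{rem}

\section{Definition and Bayes Estimates}
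\noindent We work on a probability space $(\Omega,\mathcal F,\PP)$ with a filtration $\mathbb G=(\mathcal G_t)_{t\ge0}$.

\begin{assumption}
The process $B$ is a $d$-dimensional $\mathbb G$-Brownian motion. The random variable $\tau$ is $\mathcal G_0$-measurable, takes values in $(0,+\infty)$ and has distribution $F$.
\end{assumption}

\begin{defn}
A \textit{signal} is a bounded Borel function $h:\R_+\times(0,+\infty)\times\R^d\to\R^d$. It is \textit{$\omega$-regular} if, for some $C$,
\[
|h(t,r,x)-h(t,r,y)|\le C\,\omega(|x-y|)\qquad\text{for all }t,r,x,y.
\]
The \textit{information process} $\beta$ is the $\mathbb G$-adapted solution of \eqref{eq:info}, and its \textit{innovation} $b$ is given by \eqref{eq:innov}.
\end{defn}

\begin{rem}
Nothing but measurability is required in $(t,r)$, and every Polish space is Borel isomorphic to a Borel subset of $(0,+\infty)$. So $\tau$ may encode any hidden variable, for instance the whole path of a process independent of $B$.
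\end{rem}

By the innovation lemma (see \cite[Proposition 7.2]{BBE} or \cite{FKK}), $b$ is an $\F^\beta$-Brownian motion. In particular $\F^b\subseteq\F^\beta$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(F)$, the former being applied componentwise to vectors and matrices. We abbreviate $h_t:=h(t,\cdot,\beta_t)$. The next statement is the standard filtering equation.

\begin{prop}\label{prop:bayes}
The conditional law of $\tau$ given $\mathcal F^\beta_t$ has a density $\phi_t$ with respect to $F$. The process $\phi$ has a continuous version in $L^2(F)$, with $\phi_0=1$ and
\begin{equation}\label{eq:filter}
d\beta_t=m_t\,dt+db_t,\qquad d\phi_t=\phi_t\,(h_t-m_t)\cdot db_t,\qquad m_t:=\langle\phi_t,h_t\rangle.
\end{equation}
\end{prop}
\begin{proof}
Since $h$ is bounded, the linear equation $dM_t=M_t\,h_t\cdot d\beta_t$, $M_0=1$, has a continuous solution in $L^2(F)$. For $F$-a.e.\ $r$ it is given by
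\begin{equation}\label{eq:lik}
M_t(r)=\exp\Big(\int_0^th(s,r,\beta_s)\cdot d\beta_s-\frac12\int_0^t|h(s,r,\beta_s)|^2\,ds\Big).
\end{equation}
By Girsanov's theorem, under the measure $M_t(\tau)^{-1}\PP$ the process $(\beta_s)_{s\le t}$ is a Brownian motion independent of $\tau$, and $\tau$ has distribution $F$. The Bayes formula gives $\phi_t=M_t/\langle M_t,1\rangle$. As $d\langle M_t,1\rangle=\langle M_t,1\rangle\,m_t\cdot d\beta_t$, It\^o's formula yields \eqref{eq:filter}.
\end{proof}

\section{Recovery of the Information Process}
\noindent In this section $h$ is an $\omega$-regular signal. After multiplying $\omega$ by a constant, we may assume that $\omega(1)\ge1$ and that the constant in the definition of regularity is $1$. Let $K:=\sup|h|$.

We glue two copies $(\beta,\phi)$ and $(\tilde\beta,\tilde\phi)$ along $b$. Quantities belonging to the second copy carry a tilde. Fix $N>1$ and put
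\[
D_t:=\beta_t-\tilde\beta_t,\qquad T_N:=\inf\{t:\|\phi_t\|\ge N\},
\]
\[
a(t):=\big(\E|D_{t\wedge T_N}|^2\big)^{1/2},\qquad v(t):=\big(\E\|\phi_{t\wedge T_N}-\tilde\phi_{t\wedge T_N}\|^2\big)^{1/2}.
\]
Both functions vanish at $0$, and they are locally bounded because $h$ is bounded. The constants in this section depend only on $d$, $K$, $\omega(1)$ and $N$.

The first lemma will be used to cancel the direct effect of the feedback. We denote the Brownian semigroup by $(P_s)$.

\begin{lem}\label{lem:heat}
Let $0<\ep\le1$, $0<\delta\le\Lambda(\ep)^{-2/3}$ and $t_0\ge0$. For $t_0\le t\le t_0+\delta$ define
\[
u(t,r,x):=\int_t^{t_0+\delta}P_{s-t}h(s,r,\cdot)(x)\,ds.
\]
The Jacobian matrix $\nabla u$ of $u$ in the variable $x$ satisfies
\begin{equation}\label{eq:heat}
|\nabla u|\le C\delta^{1/2},\qquad|\nabla u(t,r,x)-\nabla u(t,r,y)|\le C\delta^{-1/4}(\ep+|x-y|).
\end{equation}
Moreover, $du(t,\cdot,\beta_t)=-h_t\,dt+\nabla u(t,\cdot,\beta_t)\,d\beta_t$ in $L^2(F)$.
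\end{lem}
\begin{proof}
See Appendix \ref{app:heat}.
\end{proof}

The next lemma bounds the doubling time from below.

\begin{lem}\label{lem:double}
There is $c_*\in(0,1]$ with the following property. Let $0<\ep\le1$ and $\lambda:=\Lambda(\ep)^{2/3}$. If $a(t_0)\le\ep$ and $v(t_0)\le\lambda\ep$, then
\[
a(t)\le2\ep\quad\text{and}\quad v(t)\le2\lambda\ep\qquad\text{for }t_0\le t\le t_0+c_*/\lambda.
\]
\end{lem}
\begin{proof}
Let $\delta:=c_*/\lambda$, with $c_*\le1$ to be chosen. Note that $\lambda\ge1$, so $\delta\le c_*$. Let $a^*$ and $v^*$ be the suprema of $a$ and $v$ on $[t_0,t_0+\delta]$. By \eqref{eq:lin},
\[
|h_t-\tilde h_t|\le\lambda^{3/2}(\ep+|D_t|)
\]
uniformly in $r$. Since $\phi_t$ is a probability density and
\begin{equation}\label{eq:mdiff}
m_t-\tilde m_t=\langle\phi_t,h_t-\tilde h_t\rangle+\langle\phi_t-\tilde\phi_t,\tilde h_t\rangle,
\end{equation}
we get
\begin{equation}\label{eq:mbound}
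|m_t-\tilde m_t|\le\lambda^{3/2}(\ep+|D_t|)+K\|\phi_t-\tilde\phi_t\|.
\end{equation}

We first estimate $v^*$. By \eqref{eq:filter}, $\phi-\tilde\phi$ is the stochastic integral of
\[
(\phi_t-\tilde\phi_t)(\tilde h_t-\tilde m_t)+\phi_t\big(h_t-\tilde h_t-m_t+\tilde m_t\big).
\]
Up to time $T_N$, the norm of this integrand is at most $C\|\phi_t-\tilde\phi_t\|+C\lambda^{3/2}(\ep+|D_t|)$. The It\^o isometry gives
\[
v^*\le\lambda\ep+C\delta^{1/2}\big(v^*+\lambda^{3/2}(\ep+a^*)\big),
\]
and therefore
\begin{equation}\label{eq:vstar}
v^*/\lambda\le\ep+Cc_*^{1/2}\big(\ep+a^*+v^*/\lambda\big).
\end{equation}

To estimate $a^*$, take $u$ from Lemma \ref{lem:heat} and put
\[
u_t:=u(t,\cdot,\beta_t),\qquad J_t:=\nabla u(t,\cdot,\beta_t),\qquad U_t:=\langle\phi_t,u_t-\tilde u_t\rangle.
\]
Then $|U_t|\le C\delta^{1/2}|D_t|$ and
\[
d(u_t-\tilde u_t)=-(h_t-\tilde h_t)\,dt+(J_t-\tilde J_t)(m_t\,dt+db_t)+\tilde J_t(m_t-\tilde m_t)\,dt.
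\]
We compute $dU_t$ by the product rule and add $dD_t=(m_t-\tilde m_t)\,dt$. The first term of \eqref{eq:mdiff} cancels, and we are left with
\begin{align*}
d(D_t+U_t)={}&\Big(\langle\phi_t-\tilde\phi_t,\tilde h_t\rangle+\langle\phi_t,\tilde J_t\rangle(m_t-\tilde m_t)+\langle\phi_t,(J_t-\tilde J_t)h_t\rangle\Big)dt\\
&+\big\langle\phi_t,\ J_t-\tilde J_t+(u_t-\tilde u_t)\otimes(h_t-m_t)\big\rangle\,db_t.
\end{align*}
By \eqref{eq:heat} and \eqref{eq:mbound}, the coefficient of $dt$ is bounded by
\[
C\|\phi_t-\tilde\phi_t\|+C\big(\delta^{1/2}\lambda^{3/2}+\delta^{-1/4}\big)(\ep+|D_t|),
\]
and the coefficient of $db_t$ by $C\delta^{-1/4}(\ep+|D_t|)$. We integrate from $t_0$ to $t\wedge T_N$ on the set $\{T_N>t_0\}$. Off this set, $D_{t\wedge T_N}=D_{t_0\wedge T_N}$. Taking norms in $L^2(\PP)$, we obtain
\begin{align}
a^*&\le\ep+C\delta^{1/2}a^*+C\delta v^*+C\big((\delta\lambda)^{3/2}+\delta^{1/4}\big)(\ep+a^*)\nonumber\\
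&\le\ep+Cc_*^{1/4}\big(\ep+a^*+v^*/\lambda\big).\label{eq:astar}
\end{align}
If $c_*$ is small enough, \eqref{eq:vstar} and \eqref{eq:astar} show that the finite number $z:=\max(a^*,v^*/\lambda)$ satisfies $z\le\ep+(\ep+2z)/5$. Hence $z\le2\ep$.
\end{proof}

\begin{thm}\label{thm:pos}
If $\mathcal I(\omega)=+\infty$ and $h$ is an $\omega$-regular signal, then $\F^b=\F^\beta$.
\end{thm}
\begin{proof}
The quantity $\Lambda(\ep)^{2/3}\ep=\ep^{1/3}\omega(\ep)^{2/3}$ is at least doubled when $\ep$ is replaced by $8\ep$. So the conclusion of Lemma \ref{lem:double} for $\ep$ implies its hypothesis for $8\ep$. Let $n>k\ge0$. Starting at time $0$, apply the lemma successively with $\ep=8^{-n},8^{-n+1},\dots,8^{-k}$. This gives
\[
a(t)\le2\cdot8^{-k}\qquad\text{for }0\le t\le c_*\sum_{j=k}^n\Lambda(8^{-j})^{-2/3}.
\]
Let $n\to\infty$, using \eqref{eq:series}, and then $k\to\infty$. We find that $a$ vanishes identically. Since $T_N\to\infty$ as $N\to\infty$, it follows that $\beta=\tilde\beta$ a.s. By Remark \ref{rem:YW}, $\beta$ is $\F^b$-adapted.
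\end{proof}

\section{A Lacunary Feedback Function}\label{sec:g}
\noindent We now construct a function whose largest increments and whose mean-square increments have the same size at every scale. Fix integers $k_j$ such that
\begin{equation}\label{eq:k}
k_1\ge16,\qquad k_{j+1}\ge16k_j,\qquad\sum_{j\ge1}2^{-2j/3}\log k_j<+\infty,
\end{equation}
and define
\begin{equation}\label{eq:g}
g(x):=\sum_{j\ge1}\frac{2^j}{k_j}\sin(k_jx).
\end{equation}
This function is continuous and periodic, with $g(0)=0$ and $|g|\le1/7$. Its increments are
\[
\Delta(y,x):=g\Big(y+\frac x2\Big)-g\Big(y-\frac x2\Big)=\sum_{j\ge1}\alpha_j(x)\cos(k_jy),
\]
where $\alpha_j(x):=2^{j+1}k_j^{-1}\sin(k_jx/2)$. The mean of $\Delta(\cdot,x)^2$ over a period, and its primitive, are
\[
\sigma(x):=\frac12\sum_{j\ge1}\alpha_j(x)^2,\qquad G(x):=\int_0^x\sigma(z)\,dz.
\]
Finally, put $q(x):=2^J$ if $1/k_{J+1}<|x|\le1/k_J$. Then $q$ is nonincreasing in $|x|$ and tends to infinity as $x\to0$.

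\begin{lem}\label{lem:g}
The function $\sigma$ is of class $C^1$. For $0<|x|\le1/k_1$ and $y\in\R$:
\begin{enumerate}
\item[(i)] $|\Delta(y,x)|\le Cq(x)|x|$ and $\sigma(x)\asymp q(x)^2x^2$;
\item[(ii)] $|x\sigma'(x)|\le C\sigma(x)$;
\item[(iii)] $|G(x)|\asymp|x|\,\sigma(x)$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:qint}
\int_0^{1/k_1}q(x)^{-2/3}\,\frac{dx}x<+\infty.
\end{equation}
\end{lem}
\begin{proof}
We have $|\alpha_j(x)|\le2^j\min(|x|,2/k_j)$ and $|\alpha_j'|\le2^j$. Let $q(x)=2^J$. For $n=1,2$,
\begin{equation}\label{eq:geo}
\sum_{j\ge1}2^{nj}\min(|x|,2/k_j)\le|x|\sum_{j\le J}2^{nj}+2\sum_{j>J}\frac{2^{nj}}{k_j}\le Cq(x)^n|x|,
\end{equation}
because the terms of the last sum decrease by a factor of at least $4$, and $1/k_{J+1}<|x|$.

The case $n=1$ gives the bound on $\Delta$. It also gives $\sigma(z)\le Cq(x)^2x^2$ for all $|z|\le|x|$. On the other hand $\sigma(x)\ge\alpha_J(x)^2/2\ge cq(x)^2x^2$, since $|k_Jx|\le1$. This proves (i) and the upper bound in (iii). The lower bound in (iii) follows from $\sigma(z)\ge cq(x)^2z^2$ for $|z|\le|x|$. The series $\sigma'=\sum\alpha_j\alpha_j'$ converges uniformly, and \eqref{eq:geo} with $n=2$ gives (ii). The integral in \eqref{eq:qint} equals $\sum_j2^{-2j/3}\log(k_{j+1}/k_j)$, which is finite by \eqref{eq:k}.
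\end{proof}

The next lemma will allow us to replace $\Delta^2$ by its mean $\sigma$.

\begin{lem}\label{lem:chi}
There is a function $\chi(y,x)$ on $\R^2$, with continuous derivatives $\chi_y$, $\chi_{yy}$ and $\chi_x$, such that
\[
\tfrac12\chi_{yy}=\sigma(x)-\Delta(y,x)^2,\qquad|\chi|+|\chi_y|\le Cx^2,\qquad|\chi_x|\le C|x|.
\]
\end{lem}
\begin{proof}
Let $\sum'$ denote the sum over all $i,j\ge1$ and both signs, subject to $k_i\pm k_j\ne0$. Then $\Delta^2=\sigma+\frac12\sum'\alpha_i\alpha_j\cos((k_i\pm k_j)y)$, and the series converges absolutely and uniformly. Put
\[
\chi(y,x):={\sum}'\,\alpha_i(x)\alpha_j(x)\,\frac{\cos((k_i\pm k_j)y)}{(k_i\pm k_j)^2}.
\]
We have $|k_i\pm k_j|\ge\frac12\,16^{\max(i,j)}\ge\frac12\,4^{i+j}$. Together with $|\alpha_j(x)|\le2^j|x|$ and $|\alpha_j'|\le2^j$, this justifies termwise differentiation and gives the bounds.
\end{proof}

\begin{lem}\label{lem:choose}
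If $\mathcal I(\omega)<+\infty$, the integers in \eqref{eq:k} can be chosen so that $|g(x)-g(y)|\le C\omega(|x-y|)$ for all $x,y$.
\end{lem}
\begin{proof}
Let $n_j$ be the number of integers $n\ge0$ with $\Lambda(2^{-n})<2^j$. By \eqref{eq:series},
\[
\sum_{j\ge1}2^{-2j/3}n_j=\sum_{n\ge0}\ \sum_{j\ge1:\,2^j>\Lambda(2^{-n})}2^{-2j/3}\le C\sum_{n\ge0}\Lambda(2^{-n})^{-2/3}<+\infty.
\]
Hence $k_j:=2^{n_j+4j}$ satisfies \eqref{eq:k}. Since $\Lambda$ is monotone, $\Lambda(1/k_j)\ge2^j$, so $q(x)\le\Lambda(|x|)$. Lemma \ref{lem:g}(i) gives the claim for $|x-y|\le1/k_1$. For larger distances it holds because $g$ is bounded.
\end{proof}

\section{Separation of Solutions}\label{sec:sep}
\noindent Let $g$ be given by \eqref{eq:k} and \eqref{eq:g}. In our counterexamples, one coordinate $Y$ of the observation and a statistic $L$ for the hidden variable solve a system of the form
\begin{equation}\label{eq:sys}
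\begin{aligned}
dY_t&=p(L_t)\,f(g(Y_t))\,dt+db^1_t,&Y_0&=0,\\
dL_t&=A(g(Y_t),L_t)\,dt+\ee(g(Y_t))\cdot db_t,\qquad&L_0&=\ell.
\end{aligned}
\end{equation}
Here $b=(b^1,\dots,b^d)$ is a Brownian motion, and $Y$ and $L$ are real-valued. We fix $\ell_0\in\R$.

\begin{assumption}\label{ass:sys}
The real functions $p,f,A$ and the map $\ee:\R\to\R^d$ are smooth, with $f(0)=1$, $|\ee'(0)|=1$ and $\kappa:=p'(\ell_0)>0$.
\end{assumption}

Our aim is to show that two solutions separate at a speed which does not depend on how close they start. Let $0<\eta\le1/(4k_1)$. Let $Z=(Y,L)$ and $\tilde Z=(\tilde Y,\tilde L)$ be solutions on the same filtered space, driven by the same $b$, with
\[
L_0=\ell_0,\qquad\tilde L_0=\ell,\qquad0<|\ell-\ell_0|<\eta.
\]
We follow them up to the time
\begin{equation}\label{eq:T}
T:=1\wedge\inf\big\{t:\max(|Y_t|,|\tilde Y_t|,|L_t-\ell_0|,|\tilde L_t-\ell_0|)\ge\eta\big\}.
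\end{equation}
All estimates below refer to the interval $[0,T]$ and to small $\eta$. The constants, including those in $O(\cdot)$, are deterministic and do not depend on $\ell$, $\eta$ or the chosen solutions. The symbol $o(1)$ stands for a quantity bounded by a deterministic function of $\eta$ which tends to $0$ with $\eta$.

We introduce a scale function for $Y$ with a frozen coefficient $w$,
\[
S(x,w):=\int_0^x\exp\Big(-2w\int_0^yf(g(z))\,dz\Big)dy,
\]
and the processes
\begin{gather*}
D:=Y-\tilde Y,\qquad V:=L-\tilde L,\qquad\bar Y:=(Y+\tilde Y)/2,\\
X:=S(Y,p(L))-S(\tilde Y,p(L)),\qquad\Gamma:=G(X)/\kappa,\qquad R:=(\Gamma^2+V^6)^{1/6}.
\end{gather*}
We write $\sigma$ for $\sigma(D)$ and $\Delta$ for $\Delta(\bar Y,D)=g(Y)-g(\tilde Y)$. By Lemma \ref{lem:g}(i), $\Delta^2\le C\sigma$.

\begin{lem}\label{lem:dyn}
We have $X=(1+o(1))D$, $\sigma(X)=(1+o(1))\sigma$ and $D=o(1)R$. Furthermore,
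\begin{align}
dD&=O(|V|+\sqrt\sigma)\,dt,\label{eq:dD}\\
dV&=O(|V|+\sqrt\sigma)\,dt+\Sigma\cdot db,\qquad|\Sigma|^2=(1+o(1))\Delta^2,\label{eq:dV}\\
dX&=(\kappa+o(1))V\,dt+O(|D|)\,dt+O(|D|)\cdot db,\label{eq:dX}\\
d\Gamma&=(1+o(1))\,\sigma V\,dt+O(|\Gamma|)\,dt+O(|\Gamma|)\cdot db.\label{eq:dG}
\end{align}
\end{lem}
\begin{proof}
Since $S_x=1+o(1)$ between $Y$ and $\tilde Y$, we have $X=(1+o(1))D$. In particular $|X|\le4\eta\le1/k_1$. Lemma \ref{lem:g}(ii) gives $|\log(\sigma(X)/\sigma(D))|\le C|\log(X/D)|$ if $D\neq0$, which is the second claim. By parts (i) and (iii) of that lemma, $|X|\le Cq(4\eta)^{-2/3}|\Gamma|^{1/3}$, which is the third.

Formulas \eqref{eq:dD} and \eqref{eq:dV} follow by subtracting the two systems, because $g(Y)$ and $g(\tilde Y)$ are $o(1)$ and $|\ee'(0)|=1$.

The function $S$ is of class $C^2$ and satisfies $\frac12S_{xx}+wf(g(x))S_x=0$. The process $p(L)$ is an It\^o process with bounded coefficients, and $S_x$, $S_w$, $S_{ww}$, $S_{xw}$ are locally Lipschitz in $x$. It\^o's formula therefore gives
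\[
dX=S_x(\tilde Y,p(L))\,f(g(\tilde Y))\,\big(p(L)-p(\tilde L)\big)\,dt+O(|D|)\,dt+O(|D|)\cdot db.
\]
This is \eqref{eq:dX}. Finally, $\kappa\,d\Gamma=\sigma(X)\,dX+\frac12\sigma'(X)\,d[X,X]$. By Lemma \ref{lem:g}, $\sigma(X)|D|$ and $|\sigma'(X)|D^2$ are $O(|\Gamma|)$, and \eqref{eq:dG} follows.
\end{proof}

Where $R>0$, put $\nu:=\sigma/R^2$. We record a consequence of \eqref{eq:dV}, \eqref{eq:dG} and It\^o's formula. Let $\psi(\gamma,v)$ be smooth away from the origin. Suppose that at the point $(\Gamma,V)$
\begin{equation}\label{eq:M}
|\partial_\gamma^i\partial_v^j\psi|\le MR^{-3i-j},\qquad i+j\le2,
\end{equation}
where $M$ may depend on the point. Then, in the differential of $\psi(\Gamma,V)$, the coefficient of $db$ is $O(M(1+\sqrt\nu))$ and the drift is
\begin{equation}\label{eq:drift}
\sigma V\psi_\gamma+\tfrac12\Delta^2\psi_{vv}+M\big(o(1)\nu+O(1+\sqrt\nu)\big)=O\big(M(1+\nu)\big).
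\end{equation}
If $\Delta^2$ is replaced by its mean $\sigma$, the leading part becomes $\sigma\mathcal K\psi$, where
\[
\mathcal K:=v\,\partial_\gamma+\tfrac12\partial_v^2
\]
is the generator of a Brownian motion and its integral. That process is transient, and we use this fact in the following form.

\begin{lem}\label{lem:Psi}
There is a smooth function $\Psi$ on $\R^2\setminus\{0\}$ such that, with $R=(\gamma^2+v^6)^{1/6}$,
\[
\Psi\asymp R^{-1},\qquad\mathcal K\Psi\le-cR^{-3},\qquad|\partial_\gamma^i\partial_v^j\Psi|\le C_{ij}R^{-1-3i-j}\quad(i,j\ge0).
\]
\end{lem}
\begin{proof}
See Appendix \ref{app:Psi}.
\end{proof}

\begin{lem}\label{lem:clock}
If $\eta$ is small enough, then $R>0$ on $[0,T]$ a.s., and for all $\varrho>0$
\begin{equation}\label{eq:clock}
\E\int_0^T\nu_t\,\I_{\{\varrho/4\le R_t\le4\varrho\}}\,dt\le C.
\end{equation}
\end{lem}
\begin{proof}
We have $R_0=|\ell-\ell_0|>0$. As long as $R>0$, define
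\[
\Theta:=\Psi(\Gamma,V)+\tfrac12\Psi_{vv}(\Gamma,V)\,\chi(\bar Y,D).
\]
Since $\chi(\bar Y,D)=O(D^2)=o(1)R^2$, we have $\Theta\asymp R^{-1}$ for small $\eta$.

By \eqref{eq:drift} with $M=CR^{-1}$, the first summand has drift
\[
\sigma V\Psi_\gamma+\tfrac12\Delta^2\Psi_{vv}+R^{-1}\big(o(1)\nu+O(1+\sqrt\nu)\big).
\]
The process $D$ has finite variation and $d\bar Y=O(1)\,dt+db^1$, so It\^o's formula applies to $\chi(\bar Y,D)$. By Lemma \ref{lem:chi} and \eqref{eq:dD},
\[
d\chi(\bar Y,D)=\big(\sigma-\Delta^2+R^2\,O(1+\sqrt\nu)\big)\,dt+o(1)R^2\cdot db.
\]
The function $\Psi_{vv}$ satisfies \eqref{eq:M} with $M=CR^{-3}$. By the product rule, the second summand of $\Theta$ has drift
\[
\tfrac12\Psi_{vv}\,(\sigma-\Delta^2)+R^{-1}\big(o(1)\nu+O(1+\sqrt\nu)\big).
\]
In the sum the terms with $\Delta^2$ cancel. Thus the drift of $\Theta$ is
\[
\sigma\mathcal K\Psi+R^{-1}\big(o(1)\nu+O(1+\sqrt\nu)\big)\le R^{-1}\big(-c\nu+o(1)\nu+C+C\sqrt\nu\big).
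\]
For small $\eta$ this is at most $(C_1-c_1\nu)\Theta$, with positive constants $c_1$ and $C_1$. Consequently
\begin{equation}\label{eq:super}
e^{-C_1t}\Theta_t+c_1\int_0^te^{-C_1s}\nu_s\Theta_s\,ds
\end{equation}
is a nonnegative supermartingale when stopped at $T$ or at the first time that $R$ reaches a level $\ep<R_0$, whichever comes first. So $R$ reaches $\ep$ on $[0,T]$ with probability at most $C\ep/R_0$. Letting $\ep\to0$, we see that $R>0$ on $[0,T]$. By Fatou's lemma, \eqref{eq:super} stopped at $T$ is a supermartingale.

Let $T'$ be the first time at which $R\in[\varrho/4,4\varrho]$. Optional stopping between $T'\wedge T$ and $T\le1$ gives
\[
\E\int_{T'\wedge T}^T\nu_s\Theta_s\,ds\le C\,\E\big[\Theta_{T'}\I_{\{T'<T\}}\big]\le C/\varrho.
\]
Since $\Theta\ge c/\varrho$ whenever $R\le4\varrho$, this proves \eqref{eq:clock}.
\end{proof}

From now on $\eta$ is fixed so that Lemma \ref{lem:clock} holds, $|D|/2\le|X|\le2|D|$, and the factor $\kappa+o(1)$ in \eqref{eq:dX} is at least $\kappa/2$. The next step removes the weight $\nu$ from \eqref{eq:clock}. This is where the convergence in \eqref{eq:qint} is used.

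\begin{prop}\label{prop:occ}
Uniformly in $\ell$ and in the chosen solutions,
\[
\lim_{\delta\downarrow0}\E\int_0^T\I_{\{|Z_t-\tilde Z_t|<\delta\}}\,dt=0.
\]
\end{prop}
\begin{proof}
For small $\varrho>0$, define $x_\varrho\in(0,1/k_1]$ by $G(x_\varrho)=\kappa(4\varrho)^3$. On $\{R\le4\varrho\}$ we have $|X|\le x_\varrho$ and $|D|\le2x_\varrho$. We claim that
\begin{equation}\label{eq:shell}
\E\int_0^T\I_{\{\varrho/2\le R_t\le2\varrho\}}\,dt\le C\,\frac{x_\varrho}{\varrho}.
\end{equation}

Consider first those times counted in \eqref{eq:shell} at which $|\Gamma|\ge|V|^3$. There $|\Gamma|\ge c\varrho^3$. By Lemmas \ref{lem:g}(iii) and \ref{lem:dyn}, $\sigma\ge c|\Gamma|/|X|\ge c\varrho^3/x_\varrho$, so $\nu\ge c\varrho/x_\varrho$. By \eqref{eq:clock}, these times contribute at most $Cx_\varrho/\varrho$.

At the remaining times $V^2\ge c\varrho^2$. Take a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on $[1/2,2]$ and supported in $[1/4,4]$. By scaling, $\psi(\gamma,v):=v\,\zeta(R/\varrho)$ satisfies \eqref{eq:M} with
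\[
M=C\varrho\,\I_{\{\varrho/4\le R\le4\varrho\}}.
\]
The process $X\psi(\Gamma,V)$ is bounded by $C\varrho x_\varrho$, and its martingale part has a bounded integrand. By \eqref{eq:dX}, \eqref{eq:drift} and the product rule, its drift is at least
\[
\frac\kappa2\,V^2\zeta(R/\varrho)-C\varrho x_\varrho(1+\nu)\,\I_{\{\varrho/4\le R\le4\varrho\}}.
\]
We take expectations and use \eqref{eq:clock} and $T\le1$. This yields
\[
\E\int_0^TV_t^2\,\zeta(R_t/\varrho)\,dt\le C\varrho x_\varrho,
\]
and \eqref{eq:shell} follows.

Now integrate \eqref{eq:shell} over $\varrho\in(0,\varrho_0]$ with respect to $d\varrho/\varrho$. If $0<R_t\le\varrho_0$, the indicator equals $1$ for all $\varrho\in[R_t/2,R_t]$. In the variable $x=x_\varrho$, Lemma \ref{lem:g} gives
\[
\frac{x_\varrho}{\varrho}\le Cq(x)^{-2/3},\qquad\frac{d\varrho}{\varrho}=\frac{\sigma(x)}{3G(x)}\,dx\le C\,\frac{dx}x.
\]
Since $R>0$ on $[0,T]$, we conclude that
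\[
\E\int_0^T\I_{\{R_t\le\varrho_0\}}\,dt\le C\int_0^{x_{\varrho_0}}q(x)^{-2/3}\,\frac{dx}x.
\]
By \eqref{eq:qint}, the right-hand side tends to $0$ with $\varrho_0$. It remains to note that $|Z-\tilde Z|<\delta$ implies $R\le\delta+(G(2\delta)/\kappa)^{1/3}$.
\end{proof}

Because the estimate is uniform in $\ell$, it survives when the starting points coincide.

\begin{thm}\label{thm:sep}
Let Assumption \ref{ass:sys} hold. For each $\ell$ near $\ell_0$, let $(Z^\ell,b^\ell)$ be a solution of \eqref{eq:sys} on some filtered space. Suppose that its law converges weakly to that of $(Z,b):=(Z^{\ell_0},b^{\ell_0})$ as $\ell\to\ell_0$. Then, for every $t>0$, the conditional law of $(Z_s)_{s\le t}$ given the whole path of $b$ is a.s.\ diffuse.
\end{thm}
\begin{proof}
Let $\Pi_\ell$ be the law of the pair $(Z,\tilde Z)$ obtained by gluing $Z$ and $Z^\ell$ along the Brownian motion. We first show that $\Pi_\ell\to\Pi_{\ell_0}$ weakly. Let $H_1,H_2$ be bounded continuous functions on path space, and write $\E[H_1(Z)\,|\,b]=\hat H_1(b)$. By conditional independence,
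\[
\int H_1\otimes H_2\,d\Pi_\ell=\E\big[\hat H_1(b^\ell)H_2(Z^\ell)\big].
\]
Every $b^\ell$ has Wiener measure as its law, and $\hat H_1$ can be approximated in $L^1$ of that measure by bounded continuous functions. So the right-hand side converges to its value at $\ell_0$. Along any sequence $\ell\to\ell_0$ the marginals of $\Pi_\ell$ are tight, and the weak convergence follows.

Define $T$ on the space of pairs of paths by \eqref{eq:T}. For $s<1$, the set $\{s<T,\ |Z_s-\tilde Z_s|<\delta\}$ is open. By the portmanteau theorem and Fatou's lemma,
\[
\int_0^1\Pi_{\ell_0}\big(s<T,\ Z_s=\tilde Z_s\big)\,ds\le\liminf_{\ell\to\ell_0,\ \ell\ne\ell_0}\int_0^1\Pi_\ell\big(s<T,\ |Z_s-\tilde Z_s|<\delta\big)\,ds.
\]
Letting $\delta\downarrow0$ and using Proposition \ref{prop:occ}, we see that the left-hand side is zero. Since $T>0$, it follows that $\Pi_{\ell_0}(Z=\tilde Z\text{ on }[0,t])=0$ for every $t>0$. Remark \ref{rem:YW} completes the proof.
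\end{proof}

\section{Solution of the Innovation Problem}
\noindent We apply Theorem \ref{thm:sep} first to the estimation of an unknown sign.

\begin{thm}\label{thm:neg}
Let $g$ be given by \eqref{eq:k} and \eqref{eq:g}. Let $\theta=\theta(\tau)$ take the values $\pm1$, both with positive probability, and let $\beta$ solve \eqref{eq:coin}. For every $t>0$, given the whole innovation path $b$, the conditional laws of
\[
(\beta_s)_{s\le t}\qquad\text{and of}\qquad\big(\PP(\theta=1\,|\,\mathcal F^\beta_s)\big)_{s\le t}
\]
are a.s.\ diffuse. In particular, $\mathcal F^b_t\ne\mathcal F^\beta_t$ for every $t>0$.
\end{thm}
\begin{proof}
We parametrize the a priori law of $\theta$ by $\E\theta=\tanh\ell$, the given law corresponding to $\ell_0$. Put $I_t:=\int_0^t(1+g(\beta_s))\,d\beta_s$. By \eqref{eq:lik}, the likelihood ratio of the two signs is $e^{2I_t}$. Hence $\E[\theta\,|\,\mathcal F_t^\beta]=\tanh L_t$, where
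\begin{equation}\label{eq:Lb}
L_t=\ell+I_t,\qquad b_t=\beta_t-\int_0^t(1+g(\beta_s))\tanh(\ell+I_s)\,ds.
\end{equation}
So $(\beta,L)$ solves \eqref{eq:sys} with $d=1$ and
\[
p=\tanh,\qquad f(z)=\ee(z)=1+z,\qquad A(z,l)=(1+z)^2\tanh l.
\]
Assumption \ref{ass:sys} is satisfied.

The law of $\beta$ is a mixture of two fixed measures with weights $(1\pm\tanh\ell)/2$, so it is continuous in $\ell$ in total variation. The process $I$ is a functional of $\beta$ that does not depend on $\ell$. By \eqref{eq:Lb}, for a fixed path $\beta$ the paths $L$ and $b$ depend continuously on $\ell$. Thus the law of $(\beta,L,b)$ is weakly continuous in $\ell$. By Theorem \ref{thm:sep}, the conditional law of $(\beta_s,L_s)_{s\le t}$ given $b$ is diffuse.

On $[0,t]$, each of the two components is a functional of the other one and $b$. Indeed, $L=\ell+I$ and $\beta=b+\int\tanh L\,d[L,b]$. Hence each component has a diffuse conditional law. Finally, $\PP(\theta=1\,|\,\mathcal F_s^\beta)=(1+\tanh L_s)/2$.
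\end{proof}

Combining the two directions, we obtain the main result of the paper.

\begin{thm}\label{thm:main}
For a modulus $\omega$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^1x^{-1/3}\omega(x)^{-2/3}\,dx=+\infty$.
\item[(ii)] $\F^b=\F^\beta$ for every dimension $d$, every law of $\tau$ and every $\omega$-regular signal.
\item[(iii)] For some nonconstant $\tau$, $\F^b=\F^\beta$ for every $\omega$-regular signal in dimension one that does not depend on time.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{thm:pos} shows that (i) implies (ii), and (ii) clearly implies (iii). Suppose that (i) fails, and let $\tau$ be nonconstant. Choose $g$ as in Lemma \ref{lem:choose}, and a Borel function $\theta$ with values $\pm1$ such that $\theta(\tau)$ is nonconstant. The signal $\theta(r)(1+g(x))$ is $\omega$-regular, and $\F^b\ne\F^\beta$ by Theorem \ref{thm:neg}. So (iii) fails.
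\end{proof}

\begin{cor}
If $\omega(x)=x\log^\gamma(1/x)$ for small $x$, where $\gamma\ge0$, the innovations conjecture holds for all $\omega$-regular signals if and only if $\gamma\le3/2$. In particular, it fails for a signal which is H\"older continuous of every order less than one.
\end{cor}

In \eqref{eq:coin} the hidden variable does not move, so $(\theta,\beta)$ is a degenerate diffusion. The next result shows that this degeneracy is not the cause of the failure. The drift below has linear growth instead of being bounded, and the innovation is defined as before.

\begin{thm}\label{thm:kalman}
Let $g$ be given by \eqref{eq:k} and \eqref{eq:g}, and let $\ee(z):=(\cos z,\sin z)$. Let $(W,B)$ be a Brownian motion in $\R\times\R^2$, and let $(\vartheta,\beta)$ be the diffusion
\[
d\vartheta_t=dW_t,\qquad d\beta_t=\vartheta_t\,\ee(g(\beta^1_t))\,dt+dB_t,
\]
where $\beta_0=0$ and $\vartheta_0$ is standard normal and independent of $(W,B)$. For every $t>0$, the conditional law of $(\beta_s)_{s\le t}$ given the whole innovation path of $\beta$ is a.s.\ diffuse.
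\end{thm}
\begin{proof}
More generally, let $\vartheta_0$ be normal with mean $\ell$ and variance $1$. Given $\vartheta$, the drift is bounded on bounded time intervals. So Girsanov's theorem and the Bayes formula apply as in Proposition \ref{prop:bayes}. Put $I_t:=\int_0^t\ee(g(\beta^1_s))\cdot d\beta_s$. Since $|\ee|=1$, the process $I$ is a Brownian motion independent of $\vartheta$ under the reference measure, and the likelihood is
\[
\exp\Big(\int_0^t\vartheta_s\,dI_s-\frac12\int_0^t\vartheta_s^2\,ds\Big).
\]
This is the likelihood of the linear model in which $\vartheta$ is observed in white noise. Hence $L_t:=\E[\vartheta_t\,|\,\mathcal F^\beta_t]$ is given by the Kalman--Bucy filter \cite[Ch.~10]{LS}. The conditional variance solves $\dot v=1-v^2$ with $v(0)=1$, so it equals $1$, and
\[
dL_t=dI_t-L_t\,dt=\ee(g(\beta^1_t))\cdot db_t,\qquad d\beta_t=L_t\,\ee(g(\beta_t^1))\,dt+db_t.
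\]
Thus $(\beta^1,L)$ solves \eqref{eq:sys} with $d=2$, $p(l)=l$, $f=\cos$ and $A=0$. Assumption \ref{ass:sys} holds with $\ell_0=0$.

The law of $\vartheta$, and hence that of $\beta$, is continuous in $\ell$ in total variation. For a fixed path $\beta$, the paths $L_t=\ell e^{-t}+\int_0^te^{s-t}\,dI_s$ and $b$ depend continuously on $\ell$. So Theorem \ref{thm:sep} applies to $(\beta^1,L)$. Since this process is a nonanticipating functional of $\beta$, the claim follows.
\end{proof}

\section{Example: Pricing a Defaultable Bond}
\noindent Suppose that a company defaults at time $\tau=1$ or $\tau=3$, each with probability $1/2$. Put $\theta:=\tau-2$. The market observes the default when it occurs, and it observes the information process
\[
d\beta_t=\theta\,H(\beta_t)\,dt+dB_t,\qquad H(x):=1+\sum_{j\ge1}8^{-j}\sin(16^jx).
\]
This Weierstrass function corresponds to $k_j=16^j$ in \eqref{eq:g}, and it is H\"older continuous of order $3/4$. Before time $1$ no default can occur, so the market filtration is $\F^\beta$.

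Take $\PP$ as the pricing measure and let the interest rate be zero. A bond which pays $1$ at time $2$ if no default has occurred then has the price $Q_t=\PP(\theta=1\,|\,\mathcal F^\beta_t)$ for $t<1$. By \eqref{eq:filter},
\begin{equation}\label{eq:bond}
dQ_t=2Q_t(1-Q_t)H(\beta_t)\,db_t,\qquad d\beta_t=(2Q_t-1)H(\beta_t)\,dt+db_t.
\end{equation}
The coefficients are bounded and continuous for $Q\in[0,1]$. By the theorem of Fujisaki, Kallianpur and Kunita \cite{FKK}, every square-integrable $\F^\beta$-martingale is a stochastic integral with respect to $b$. So $b$ is the only source of risk in the sense of martingale representation.

Nevertheless, by Theorem \ref{thm:neg}, the price path on any interval $[0,t]$, $0<t<1$, has a diffuse conditional law given $b$. In particular, no approximation scheme for \eqref{eq:bond} whose only random input is $b$ can converge to the price path in probability. If the series defining $H$ is cut off after finitely many terms, however many, Theorem \ref{thm:pos} applies and the price is a nonanticipating functional of $b$.

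\appendix
\section{Proof of Lemma \ref{lem:heat}}\label{app:heat}
\noindent Let $\varphi=h(t,r,\cdot)$ for some $t$ and $r$, and let $\xi$ be a standard Gaussian vector in $\R^d$. Gaussian integration by parts gives
\begin{align*}
\nabla P_s\varphi(x)&=s^{-1/2}\,\E\big[\varphi(x+\sqrt s\,\xi)\otimes\xi\big],\\
\nabla^2P_s\varphi(x)&=s^{-1}\,\E\big[\big(\varphi(x+\sqrt s\,\xi)-\varphi(x)\big)\otimes(\xi\otimes\xi-\mathrm{Id})\big].
\end{align*}
The first formula shows that $|\nabla P_s\varphi|\le Cs^{-1/2}$, which proves the first bound in \eqref{eq:heat}. Since $\omega(\sqrt s\,|\xi|)\le\omega(\sqrt s)(1+|\xi|)$, the two formulas also give
\[
|\nabla P_s\varphi(x)-\nabla P_s\varphi(y)|\le C\min\Big(\frac{\omega(|x-y|)}{\sqrt s},\ \frac{\omega(\sqrt s)}{s}\,|x-y|\Big).
\]
We integrate this over $s\in(0,\delta]$, noting that $\delta\le1$. For $s\le\ep^2$ we use the first term. By \eqref{eq:lin}, its integral is at most
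\[
C\ep\,\omega(|x-y|)\le C\omega(\ep)(\ep+|x-y|)\le C(\ep+|x-y|).
\]
For $\ep^2<s\le\delta$ we use the second term, together with
\[
\omega(\sqrt s)\le\min\big(\Lambda(\ep)\sqrt s,\ \omega(1)\big)\le C\big(\Lambda(\ep)\sqrt s\big)^{1/4}.
\]
Its integral is at most $C(\Lambda(\ep)\sqrt\delta)^{1/4}|x-y|$. Since $\Lambda(\ep)\le\delta^{-3/2}$, this is at most $C\delta^{-1/4}|x-y|$, and \eqref{eq:heat} is proved.

For the last statement, replace $h$ by $h^n:=P_{1/n}h$. The corresponding function $u^n$ has bounded continuous derivatives of all orders in $x$, and
\[
u^n(t,r,x)=\int_t^{t_0+\delta}\Big(\frac12\sum_{i=1}^d\partial_{x_i}^2u^n+h^n\Big)(s,r,x)\,ds.
\]
The integrand is bounded and Lipschitz in $x$, uniformly in $(s,r)$. So It\^o's formula applies and gives the asserted identity for $u^n$ and $h^n$. As $n\to\infty$, we have $h^n\to h$ uniformly. Therefore $u^n\to u$ and $\nabla u^n\to\nabla u$ uniformly, and the identity passes to the limit. \qed

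\section{Proof of Lemma \ref{lem:Psi}}\label{app:Psi}
\noindent Up to a constant, Kolmogorov's transition density from $(\gamma,v)$ to the origin is
\[
\pi_t(\gamma,v):=t^{-2}\exp\Big(-\frac{6\gamma^2}{t^3}-\frac{6\gamma v}{t^2}-\frac{2v^2}{t}\Big).
\]
Differentiation shows that
\[
\partial_t\pi_t=\mathcal K\pi_t=\Big(\frac{18\gamma^2}{t^4}+\frac{12\gamma v}{t^3}+\frac{2v^2}{t^2}-\frac2t\Big)\pi_t.
\]
The form $6x^2+6xy+2y^2$ is positive definite. Hence the integral
\[
\Psi(\gamma,v):=\int_0^\infty t^{1/2}\,\pi_t(\gamma,v)\,dt
\]
converges locally uniformly on $\R^2\setminus\{0\}$, together with all its derivatives. The function $\Psi$ is positive, and integration by parts gives
\[
\mathcal K\Psi=\int_0^\infty t^{1/2}\,\partial_t\pi_t\,dt=-\frac12\int_0^\infty t^{-1/2}\,\pi_t\,dt<0.
\]
The substitution $t\mapsto\varrho^2t$ shows that $\Psi(\varrho^3\gamma,\varrho v)=\varrho^{-1}\Psi(\gamma,v)$ for $\varrho>0$. Under the same dilations, $\mathcal K\Psi$ is homogeneous of degree $-3$ and $\partial_\gamma^i\partial_v^j\Psi$ of degree $-1-3i-j$. The bounds now follow from the compactness of the set $\{R=1\}$. \qed

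\end{document}
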